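\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\title{Maximum Principle and Sharp Tails for the Passive Scalar\\ in the Kraichnan Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the tails of the stationary passive scalar in the rough Kraichnan model on the torus: at vanishing diffusivity they are neither exponential nor Gaussian, and their exponent is $2(d+2)/(d+2+\xi)$. The proofs rest on a stochastic Moser iteration and on a spectral estimate for the $n$-particle operator which is sharp in $n$.
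\end{abstract}

\section{Introduction}

We study the following stochastic PDE on the torus $\T=\R^d/\Z^d$, $d\ge2$:
\begin{equation}\label{SPDE}
d\theta_t+\sum_m\sigma_m\cdot(\nabla\theta_t+g)\circ dB^m_t=\kappa\Delta\theta_t\,dt+\sum_jf_j\,d\widetilde B^j_t .
\end{equation}
Here $W=\sum_m\sigma_mB^m$ is the incompressible velocity field of Kraichnan \cite{K}, whose increments over a distance $r$ have variance of order $r^\xi$, with $0<\xi<2$. The diffusivity is $\kappa\in]0,1]$. The scalar is fed by a mean gradient $g\in\R^d$, by random sources $f_j$, or by both. We denote by $\theta$ the stationary solution with zero mean at a fixed time, and by $\Theta$ its value at an independent uniform point of $\T$.

The shape of the tails of $\Theta$ is a classical problem of scalar turbulence, see \cite{SS00}. Pumir, Shraiman and Siggia \cite{PSS} predicted exponential tails for a randomly advected scalar, and such tails were reported in the experiments \cite{G,JW}. The usual explanation \cite{SS94,SS00} is the following. A parcel of fluid which escapes mixing during a time $t$ collects a Gaussian fluctuation with variance of order $t$. If the escape has probability $e^{-ct}$, optimizing $e^{-ct-s^2/t}$ in $t$ gives a tail $e^{-c's}$.

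For smooth velocities this picture is supported by explicit computations \cite{SS94,CFKL,BGK}. In the same regime, the decay rate of the $p$-th moment of an unforced scalar is predicted to be constant for large $p$ \cite{BF}. Rigorous tail estimates exist for random shear flows, where the equation can be solved \cite{M,BM}. For rough velocities, Balkovsky and Lebedev \cite{BL} studied high moments by a saddle-point approximation in large dimension. The mathematical theory of the rough model includes the construction of the solution for $\kappa=0$ \cite{LR}, estimates for correlation functions of a fixed order \cite{EX,H}, the decay of the mean energy uniformly in $\kappa$ \cite{R}, and a bound on the second moment of the uniform norm \cite{DGP}.

We know of no result which identifies the tails in the rough model. This requires the dependence of the moments on their order, and our purpose is to find it. Under the hypotheses of Section 2.2 we obtain in particular:

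\begin{theorem}\label{main}
Let
\[
\beta=\frac{2(d+2)}{d+2+\xi}.
\]
There are constants $c,C,s_0>0$, independent of $\kappa\in]0,1]$, such that for all $s\ge s_0$,
\[
e^{-C(s^\beta+\kappa s^2)}\le P(|\Theta|>s)\le P(\|\theta\|_\infty>s)\le e^{-c(s^\beta+\kappa s^2)}.
\]
\end{theorem}

Since $4/3<\beta<2$, the far tails at vanishing diffusivity are never exponential and never Gaussian. The explanation above fails because the probability of escaping mixing during a time $t$ is much smaller than $e^{-ct}$. Its logarithm is of order $-t^{(d+2)/\xi}$ (Theorem \ref{decay}). The same theorem shows that the $p$-th moment of an unforced scalar decays at a rate of order $p^{1-\xi/(d+2)}+\kappa p$.

Our estimate of the uniform norm follows the scheme used by Denis, Matoussi and Zhang \cite{DMZ} for the obstacle problem, which builds on Denis, Matoussi and Stoica \cite{DMS}. In \cite{DMZ}, a singular measure enters It\^o's formula for the $L^l$-norms with a favourable sign and is discarded. One then runs Moser's iteration, raising each inequality to a geometrically small power, so that the order of the moment stays fixed as $l\to\infty$. We treat the dissipation $\kappa|\nabla\theta|^2$ as they treat the reflection measure.

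This leaves no gradient term to which Sobolev's inequality could be applied, and the gain of integrability must come from the noise. We obtain it from the main new estimate of the paper: on functions with zero mean in each variable, the $n$-particle operator is bounded below by $cn^{1-\xi/(d+2)}$. The proof starts from an ellipticity bound of the kind studied in \cite{EX,H}. It then improves the exponent by cutting space into boxes, a device of many-body theory which goes back to \cite{DL}. The matching lower bounds on the moments come from time reversal and the pigeonhole principle.

Section 2 contains the notation and the hypotheses. In Section 3 we estimate the uniform norm of solutions without source. Section 4 deals with the stationary solution and the lower bounds. Three technical lemmas are proved in the Appendix.

\section{Preliminaries}

\subsection{Spaces and notation}

We write $(\cdot,\cdot)$ for $L^2$ scalar products and $\|\cdot\|_l$ for $L^l$-norms in space. For a random function $u$ we set
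\[
\|u\|_{l;p}=\big(E\|u\|_l^p\big)^{1/p}.
\]
The coordinates of a point $x$ are $x^1,\dots,x^d$, and $e_1,\dots,e_d$ is the canonical basis. A function $F(x_1,\dots,x_n)$ of $n$ points is \emph{centred} if its integral in each $x_i$ vanishes. If $A$ is an operator on functions of one point, $A^{(i)}$ denotes its action on the variable $x_i$. For a vector field $h$ we put
\[
J_hF=\sum_{i=1}^nh(x_i)\cdot\nabla_iF .
\]
We shall use throughout
\[
\gamma=2-\xi,\qquad \alpha_*=\frac{d+\gamma}{d+2}=1-\frac{\xi}{d+2},\qquad T_p=\frac1{\kappa+p^{-\xi/(d+2)}}\quad(p\ge1).
\]
Note that $T_p\le T_{p'}\le(p'/p)T_p$ for $p\le p'$. The constants $c,C>0$ may change from line to line. They may depend on $d$, $\xi$, the source and fixed test functions, but never on $\kappa$, $n$, $p$ or time. We write $X\asymp Y$ if $cY\le X\le CY$.

\subsection{Hypotheses}

The processes $B^m$, $\widetilde B^j$ are independent two-sided Brownian motions, and $\cF_t$ is the completed $\sigma$-field generated by their increments before time $t$. Let $\Pi_k$ be the orthogonal projection on $k^\perp$.

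\medskip\noindent\textbf{Assumption (H):} The $\sigma_m$ are the real divergence-free Fourier modes, normalized so that
\[
\sum_m\sigma_m(x)\otimes\sigma_m(y)=\Gamma(x-y),\qquad \Gamma(z)=\sum_{k\in\Z^d\setminus\{0\}}|k|^{-d-\xi}\,\Pi_k\,e^{2\pi ik\cdot z}.
\]

\noindent\textbf{Assumption (S):} The $f_j$ are smooth with zero mean, and $\sum_j\|f_j\|^2_\infty<\infty$. The vector $g$ and the functions $f_j$ are not all zero.

\medskip
Both assumptions are in force from now on. We have $\Gamma(0)=2\kappa_0I$ for some $\kappa_0>0$, and $|\Gamma(0)-\Gamma(z)|\le C|z|^\xi$. We put $\bar\kappa=\kappa+\kappa_0$. The law of $W$ is invariant under translations, and under permutations and reflections of the coordinates. Every smooth divergence-free field with zero mean is a combination of the $\sigma_m$ with square summable coefficients.

\subsection{Weak solutions}

We shall need to add a smooth, deterministic, divergence-free drift $b(x)$. The It\^o form of the equation is then
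\begin{equation}\label{ito}
du_t=(\bar\kappa\Delta u_t-b\cdot\nabla u_t)\,dt-\sum_m\sigma_m\cdot(\nabla u_t+g)\,dB_t^m+\sum_jf_j\,d\widetilde B^j_t .
\end{equation}
It is coercive because $\kappa>0$. Hence each initial value in $L^2$ gives a unique adapted weak solution, continuous in $L^2$ and locally square integrable in $H^1$ \cite{KR}. We say that the equation is \emph{without source} when $g$ and the $f_j$ are replaced by $0$.

We use It\^o's formula for $\int\eta\,\varphi(u)\,dx$, where $\eta$ is smooth and $\varphi\in C^2(\R)$ has a bounded second derivative \cite{DMS,DG}. Without source, it reads
\begin{equation}\label{itof}
\begin{split}
d(\varphi(u),\eta)={}&(\varphi(u),\bar\kappa\Delta\eta+b\cdot\nabla\eta)\,dt+\sum_m(\varphi(u),\sigma_m\cdot\nabla\eta)\,dB^m\\
&-\kappa\,(\varphi''(u)|\nabla u|^2,\eta)\,dt .
\end{split}
\end{equation}
For this formula it is enough that $u$ solves the equation near the support of $\eta$.

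The $n$-particle operator $H_n$ is the self-adjoint operator on $L^2(\T^n)$ associated with the Dirichlet form
\[
\cE_n(F)=\kappa\sum_{i=1}^n\|\nabla_iF\|_2^2+\frac12\sum_m\|J_{\sigma_m}F\|^2_2,\qquad F\in H^1(\T^n).
\]
The following facts are standard, see for instance \cite{LR}.

\begin{proposition}\label{flow}
The equation without source is solved by random linear operators $S^b_{s,t}$ on $L^2(\T)$. They depend only on the increments of $W$ on $[s,t]$, and $S^b_{r,t}=S^b_{s,t}S^b_{r,s}$ a.s. Moreover:
\begin{enumerate}
\item $S^b_{s,t}$ preserves positivity, constants and the mean, contracts each $L^l$-norm, and
\begin{equation}\label{sub}
|S^b_{s,t}u|^r\le S^b_{s,t}|u|^r,\qquad r\ge1,\ u\in L^{2r}.
\end{equation}
\item For drifts $b_1,\dots,b_n$ and $u_1,\dots,u_n\in L^2$,
\begin{equation}\label{moment}
E\bigotimes_{i}S^{b_i}_{0,t}u_i=e^{-t(H_n+\sum_ib_i(x_i)\cdot\nabla_i)}\bigotimes_iu_i .
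\end{equation}
\item The pair of adjoints $\big((S^b_{s,t})^*,(S^0_{s,t})^*\big)$ has the law of $(S^{-b}_{s,t},S^0_{s,t})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\eta=1$ and $\varphi$ convex in \eqref{itof}. Only the last term remains, and it is non-positive. So the $L^2$-norm decreases pathwise, and the sign and the mean are preserved. We define $S^b_{s,t}$ on a countable dense $\mathbb Q$-linear space of continuous functions and extend it by continuity. The flow property follows from uniqueness. Writing $|\cdot|^r$ as a countable supremum of affine functions gives \eqref{sub}.

Next, apply It\^o's formula to $\prod_i(S_{0,t}^{b_i}u_i,v_i)$, where the $v_i$ are trigonometric polynomials. It shows that the left side of \eqref{moment} is an $H^1$ weak solution of the corresponding parabolic equation, and such a solution is unique. Finally, taking the adjoint of the semigroup in \eqref{moment} changes $b_i$ into $-b_i$. The matrix elements of the two pairs in 3 are therefore bounded random variables with the same joint moments.
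\end{proof}

We omit the index $b$ when $b=0$, and write $S_t=S_{0,t}$. Let $\vartheta^b_{s,t}$ be the solution of \eqref{ito} at time $t$ which vanishes at time $s$. It has zero spatial mean and zero expectation, and
\begin{equation}\label{cocycle}
\vartheta_{r,t}=S_{s,t}\vartheta_{r,s}+\vartheta_{s,t},\qquad r\le s\le t .
\end{equation}
On functions with zero mean, $S_t$ has norm at most $e^{-4\pi^2\kappa t}$. So the stationary solution is $\theta_t=\lim_{s\to-\infty}\vartheta_{s,t}$, and we take $\theta=\theta_0$.

\section{$L^p$-estimate for the uniform norm of solutions without source}

The result of this section says that, as far as moments of order $p$ are concerned, the scalar is smoothed and damped on the time scale $T_p$.

\begin{theorem}\label{unif}
There are constants $\nu,c,C>0$, depending only on $d$ and $\xi$, with the following properties.
\begin{enumerate}
\item If $n\ge4$ is even, $l\ge2$, $u\in L^l$ and $0<t\le T_n$, then
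\[
\|S_tu\|_{\infty;n}\le(4eT_n/t)^{4\nu/l}\,\|u\|_l .
\]
\item If $p\ge2$, $u\in L^2$ has zero mean and $t\ge T_p$, then
\[
\|S_tu\|_{\infty;p}\le Ce^{-ct/T_p}\|u\|_2 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By independence, both estimates extend to $\cF_0$-measurable $u$, with $\|u\|_{l;n}$ and $\|u\|_{2;p}$ on the right.
\end{remark}

The proof has three steps. We first bound a local model of $\cE_n$ from below, then transfer the bound to $H_n$, and finally iterate.

\subsection{The case of a cube}

For each $e\in\{e_1,\dots,e_d\}$, fix a smooth divergence-free field $h^e$ on $\R^d$, compactly supported in the open unit ball and equal to $e$ on the ball of radius $1/2$. Put $h^e_{y,r}=h^e((\cdot-y)/r)$ and $Q=]0,1[^d$. All cubes are open, with sides parallel to the axes. For a cube $K\subset Q$ and $F\in C^\infty(\overline Q^{\,n})$ we define
\[
\cI_K(F)=\sum_e\iint_{B(y,r)\subset K}\|J_{h^e_{y,r}}F\|_2^2\;r^{\xi-d-1}\,dy\,dr .
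\]
We set $\lambda_0=0$ and, for $n\ge1$,
\[
\lambda_n=\inf\big\{\cI_Q(F):\ F\in C^\infty(\overline Q^{\,n})\text{ centred},\ \|F\|_2=1\big\}.
\]

\begin{lemma}\label{base}
We have $\lambda_n\ge c$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Given distinct points $x_1,\dots,x_n\in Q$, let $\rho_i$ be the distance from $x_i$ to $\partial Q\cup\{x_j:j\ne i\}$. Suppose that $r<\rho_i/2$ and $|y-x_i|<r/2$. Then $B(y,r)$ lies in $Q$ and contains $x_i$ but no other $x_j$, so $J_{h^e_{y,r}}F=e\cdot\nabla_iF$. These sets of parameters $(y,r)$ are disjoint for different $i$, and the $i$-th one has mass $c\rho_i^\xi$. Hence
\[
\cI_Q(F)\ge c\sum_{i=1}^n\int_{Q^n}\rho_i^\xi\,|\nabla_iF|^2 .
\]
If $F$ is centred, Lemma \ref{poincare} in the variable $x_i$ bounds each integral below by $c\|F\|^2_2/n$.
\end{proof}

Let $\pi_K$ be the orthogonal projection of $L^2(Q)$ on the functions which vanish outside $K$ and have zero mean. The operator
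\[
N_K=\sum_{i=1}^n\pi_K^{(i)}
\]
is a sum of commuting projections, so its spectrum lies in $\{0,\dots,n\}$. Functions of $N_K$, such as $\lambda_{N_K}$, are defined by spectral calculus.

\begin{lemma}\label{local}
If $K$ has side $\ell$, then $\cI_K(F)\ge\ell^{-\gamma}(F,\lambda_{N_K}F)$ for all $F\in C^\infty(\overline Q^{\,n})$.
\end{lemma}

\begin{proof}
We use the Hoeffding decomposition $F=\sum_IF_I$, where $I\subset\{1,\dots,n\}$ and
\[
F_I=\prod_{i\in I}\pi_K^{(i)}\prod_{i\notin I}(1-\pi_K^{(i)})F .
\]
It is orthogonal, and $N_KF_I=|I|F_I$. Let $h$ be divergence-free with compact support in $K$. On functions which are smooth in $K$ we have $h\cdot\nabla=\pi_K(h\cdot\nabla)=(h\cdot\nabla)\pi_K$. Therefore
\[
\|J_hF\|_2^2=\sum_I\Big\|\sum_{i\in I}h(x_i)\cdot\nabla_iF_I\Big\|_2^2 .
\]
Fix the variables $x_i$, $i\notin I$. Then $F_I$ vanishes outside $K^I$, and on $K^I$ it is centred and smooth up to the boundary. We rescale $K$ to $Q$. The measure $r^{\xi-d-1}dy\,dr$ gives a factor $\ell^\xi$ and the gradients give $\ell^{-2}$. So the term with index $I$ contributes at least $\ell^{-\gamma}\lambda_{|I|}\|F_I\|_2^2$ to $\cI_K(F)$.
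\end{proof}

Let $M\ge2$ be an integer and $\ell=1/M$. We divide $Q$ into $M^d$ \emph{cells} of side $\ell$. A \emph{block} is a cube of side $2\ell$ made of $2^d$ cells. Each point belongs to at most $2^d$ blocks.

The next lemma is a Sobolev inequality for the operators $N_K$. Since the blocks overlap, these operators do not commute. We get round this by giving each particle weights which act only on the other particles.

\begin{lemma}\label{sobolev}
Let $\frac d{d+2}<a<1$, and let $F$ be centred with $\|F\|_2=1$. Put $Y=\ell^d\sum_K(F,N_K^aF)$, where the sum is over the blocks. Then
\[
n\ell^{d+2}\le C\,Y(1+Y),
\]
where $C$ depends only on $a$ and $d$.
\end{lemma}

\begin{proof}
Put $s=a/(1-a)>d/2$ and let $s'$ be the conjugate exponent. Choose $\eps>0$ such that $(d-2+\eps)s'<d$. Let $x_K$ be the centre of $K$ and $\psi_K(x)=(\ell+|x-x_K|)^{2-d-\eps}$. Then
\begin{equation}\label{psi}
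\sum_K\psi_K(x)^{s'}\le C\ell^{-d},\qquad x\in Q .
\end{equation}

Fix $i$, and let $\Lambda_{K,i}=1+\sum_{j\ne i}\pi_K^{(j)}$. This operator commutes with every operator acting on $x_i$ alone. Let $R_K$ be the operators of Lemma \ref{chain}. Since $F$ has zero mean in $x_i$,
\[
1=\sum_K\big(\pi_K^{(i)}F,R_K^{(i)}F\big)=\sum_K\Big(\Lambda_{K,i}^{(a-1)/2}\pi_K^{(i)}F,\ R_K^{(i)}\Lambda_{K,i}^{(1-a)/2}F\Big).
\]
Put $X_i=\sum_K(F,\pi_K^{(i)}\Lambda_{K,i}^{a-1}F)$. The Cauchy--Schwarz inequality and the bound in Lemma \ref{chain} give
\[
1\le C\,X_i\;\ell^{d-2}\sum_K\big(F,\psi_K(x_i)\Lambda_{K,i}^{1-a}F\big).
\]
For a fixed $K$, Young's inequality for commuting operators gives
\[
\psi_K(x_i)\Lambda_{K,i}^{1-a}\le\psi_K(x_i)^{s'}+\Lambda_{K,i}^a .
\]
We also have $\Lambda_{K,i}^a\le1+N_K^a$. Together with \eqref{psi}, this yields $1\le CX_i\,\ell^{-2}(1+Y)$.

On the range of $\pi_K^{(i)}$ we have $\Lambda_{K,i}=N_K$. Hence $\sum_i\pi_K^{(i)}\Lambda_{K,i}^{a-1}=N_K^a$, that is, $\sum_iX_i=\ell^{-d}Y$. We conclude by summing over $i$.
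\end{proof}

\begin{proposition}\label{gap}
We have $\lambda_n\ge c\,n^{\alpha_*}$ for all $n\ge1$.
\end{proposition}

\begin{proof}
Fix $a$ with $\frac d{d+2}<a<\alpha_*$, which is possible because $\xi<2$. Suppose that, for some $\alpha\in[0,a]$, we have $\lambda_k\ge ck^\alpha$ for all $k\ge1$. Then $\lambda_k\ge cn^{\alpha-a}k^a$ for $0\le k\le n$.

Take $M=\max(2,\lfloor n^{1/(d+2)}\rfloor)$, so that $n\ell^{d+2}\asymp1$. For $F$ centred with norm $1$, Lemma \ref{sobolev} gives $Y\ge c$. A ball lies in at most $2^d$ blocks, so Lemma \ref{local} implies
\[
2^d\,\cI_Q(F)\ge\sum_K\cI_K(F)\ge c\,\ell^{-\gamma}\,n^{\alpha-a}\,\ell^{-d}\,Y\ge c\,n^{\alpha+\alpha_*-a}.
\]
The exponent $\alpha$ has thus been increased by the fixed amount $\alpha_*-a$. By Lemma \ref{base} we may start from $\alpha=0$. After finitely many steps the bound holds with $\alpha=a$, and one more step gives $\alpha_*$.
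\end{proof}

\subsection{The $n$-particle semigroup}

We identify $Q$ with a fundamental domain of $\T$. For $j\ge0$, let $P_j$ be the operator of averaging over the dyadic cubes of side $2^{-j}$. In particular $P_0$ is the mean.

\begin{lemma}\label{form}
For all $j\ge0$ and $F\in H^1(\T^n)$,
\begin{equation}\label{star}
\cE_n(F)\ge\frac{c\,2^{j\gamma}}{T_n}\sum_{i=1}^n\|(1-P_j^{(i)})F\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $F$ is smooth. We first show that $\cI_Q(F)\le C\cE_n(F)$. Fix $x_1,\dots,x_n$ and consider the vector measure $\mu=\sum_i\nabla_iF\,\delta_{x_i}$. By (H),
\[
\sum_m|J_{\sigma_m}F|^2=\sum_{k\ne0}|k|^{-d-\xi}|\Pi_k\hat\mu(k)|^2 .
\]
The Fourier transform of $h^e$ satisfies $\hat h^e(\zeta)\perp\zeta$ and $\hat h^e(0)=0$. For $r\le1/2$, Parseval's identity gives
\[
\int_\T|J_{h^e_{y,r}}F|^2dy\le r^{2d}\sum_{k\neq0}|\hat h^e(rk)|^2\,|\Pi_k\hat\mu(k)|^2 .
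\]
Since $\int_0^\infty r^{d+\xi-1}|\hat h^e(rk)|^2dr\le C|k|^{-d-\xi}$, the claim follows.

Now let $K$ run over the dyadic cubes of side $2^{-j}$. They are disjoint and $\sum_K\pi_K=1-P_j$. By Proposition \ref{gap}, $\lambda_k\ge cn^{\alpha_*-1}k$ for $0\le k\le n$. So Lemma \ref{local} gives
\[
\cI_Q(F)\ge\sum_K\cI_K(F)\ge c\,2^{j\gamma}\,n^{-\xi/(d+2)}\sum_i\|(1-P_j^{(i)})F\|_2^2 .
\]
Finally, $\kappa\|\nabla_iF\|_2^2\ge c\kappa4^j\|(1-P_j^{(i)})F\|^2_2$ by Poincar\'e's inequality. Adding the two bounds proves \eqref{star}.
\end{proof}

We write $\operatorname{Ent}(F^2)=\int F^2\log(F^2/\|F\|_2^2)$, and recall a theorem of Davies and Simon \cite[Corollary 2.2.8]{D}. Let $e^{-tH}$ be a symmetric Markov semigroup with Dirichlet form $\cE$. Suppose that
\[
\tfrac12\operatorname{Ent}(F^2)\le\eps\,\cE(F)+\omega(\eps)\|F\|_2^2\qquad\text{for all }\eps>0,
\]
with $\omega$ continuous and decreasing. Then $\|e^{-tH}\|_{L^2\to L^\infty}\le\exp\big(t^{-1}\int_0^t\omega(\eps)\,d\eps\big)$.

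\begin{lemma}\label{ultra}
There is $\nu=\nu(d,\xi)$ such that $\|e^{-tH_n}\|_{L^2\to L^\infty}\le(eT_n/t)^{\nu n}$ for $0<t\le T_n$.
\end{lemma}

\begin{proof}
For a function $u$ on $\T$, put $\cD(u)=\sum_{j\ge0}2^{j\gamma/2}\|(1-P_j)u\|_2^2$. Define $2^*>2$ by $d(\frac12-\frac1{2^*})=\frac\gamma8$. Since $(P_{j+1}-P_j)u$ is constant on cubes of side $2^{-j-1}$,
\[
\|(P_{j+1}-P_j)u\|_{2^*}\le2^{(j+1)\gamma/8}\|(1-P_j)u\|_2 .
\]
Summing over $j$ gives $\|u\|_{2^*}^2\le C(\|u\|_2^2+\cD(u))$. If $\|u\|_2=1$, Jensen's inequality then yields, for every $\eps>0$,
\[
\operatorname{Ent}(u^2)\le\frac{2^*}{2^*-2}\log\|u\|_{2^*}^2\le\eps\,\cD(u)+C\log(e+1/\eps).
\]
We apply this in each variable and use the subadditivity of entropy on a product space. By \eqref{star},
\[
\sum_i\sum_j2^{j\gamma/2}\|(1-P_j^{(i)})F\|^2_2\le CT_n\,\cE_n(F).
\]
So the hypothesis of the Davies--Simon theorem holds with $\omega(\eps)=Cn\log(e+T_n/\eps)$.
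\end{proof}

\subsection{Proof of Theorem \ref{unif}}

Let $n\ge4$ be even and $v\in L^2$. Averaging \eqref{moment} over the $n$-th power of a dyadic cube gives $E(P_jS_tv(x))^n\le\|e^{-tH_n}v^{\otimes n}\|_\infty$. By Fatou's lemma,
\begin{equation}\label{diag}
E\|S_tv\|_n^n\le\|e^{-tH_n}v^{\otimes n}\|_\infty .
\end{equation}
Let $0<t-s\le T_n$ and let $v$ be $\cF_s$-measurable. Lemma \ref{ultra}, independence and Jensen's inequality give
\begin{equation}\label{dom}
E\big[\|S_{s,t}v\|_4^{nk}\,\big|\,\cF_s\big]\le\Big(\frac{eT_n}{t-s}\Big)^{\nu nk}\|v\|_2^{nk},\qquad0<k\le1 .
\end{equation}
This inequality plays the part of the domination inequality in \cite{DMS,DMZ}.

To prove 1, put $t_j=(1-2^{-j})t$, $l_j=2^jl$, $u_j=S_{t_j}u$ and $a_j=\|u_j\|_{l_j}^n$. By \eqref{sub},
\[
|u_{j+1}|^{l_j/2}\le S_{t_j,t_{j+1}}|u_j|^{l_j/2}.
\]
We apply \eqref{dom} with $v=|u_j|^{l_j/2}$ and $k=2/l_j$, and get
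\[
Ea_{j+1}\le\big(e\,2^{j+1}T_n/t\big)^{2\nu n/l_j}\,Ea_j .
\]
Since $\sum_j2^{-j}=2$ and $\sum_j(j+1)2^{-j}=4$, it follows that $Ea_j\le(4eT_n/t)^{4\nu n/l}\|u\|_l^n$ for all $j$. We have $\|S_tu\|^n_{l_j}\le a_j$, so 1 follows by monotone convergence.

To prove 2, let $n$ be the smallest even integer with $n\ge\max(p,4)$. Then $T_p\le T_n\le2T_p$. By \eqref{moment}, the semigroup $e^{-tH_n}$ preserves centred functions. By \eqref{star} with $j=0$, its norm on them is at most $e^{-cnt/T_n}$. Put $s=T_p/2$. From \eqref{diag} and Lemma \ref{ultra},
\[
E\|S_{t-s}u\|_2^n\le\|e^{-sH_n}\|_{L^2\to L^\infty}\,\|e^{-(t-2s)H_n}u^{\otimes n}\|_2\le C^ne^{-cnt/T_p}\|u\|_2^n .
\]
It remains to apply 1 on $[t-s,t]$ with $l=2$.\hfill$\Box$

\section{Maximum principle for the stationary solution}

We first bound $\theta$ from above. We then construct velocity fields which do not mix, and use them to show that this bound and Theorem \ref{unif} are sharp.

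\subsection{It\^o's formula and the upper bound}

\begin{lemma}\label{short}
For $p\ge2$ and $s\le t$ we have $\|\vartheta^b_{s,t}\|_{p;p}\le C\sqrt{p(t-s)}$, with $C$ independent of $b$.
\end{lemma}

\begin{proof}
For $R>0$, define $\varphi$ by $\varphi(0)=\varphi'(0)=0$ and $\varphi''(x)=p(p-1)(|x|\wedge R)^{p-2}$. Then $\varphi''\le p^2\varphi^{1-2/p}$. Put $u_t=\vartheta^b_{s,t}$ and $y(t)=E\int\varphi(u_t)\,dx$. It\^o's formula gives
\[
y'=E\int_\T\varphi''(u)\Big(-\kappa|\nabla u|^2+2\kappa_0\,g\cdot\nabla u+\kappa_0|g|^2+\frac12\sum_jf_j^2\Big)dx .
\]
The first term is non-positive. The second is a derivative of $\varphi'(u)$, so its integral vanishes. Hence $y'\le Cp^2y^{1-2/p}$, which gives $y(t)^{2/p}\le2Cp(t-s)$. We let $R\to\infty$.
\end{proof}

\begin{proposition}\label{upper}
For $p\ge2$ we have $\|\theta\|_{\infty;p}\le C\sqrt{pT_p}$.
\end{proposition}

\begin{proof}
It suffices to treat even integers $p=n\ge\max(4,16\nu)$. Put $s_j=-2^jT_n$ for $j\in\Z$. By \eqref{cocycle},
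\[
\theta=\sum_{j\in\Z}S_{s_j,0}\,\vartheta_{s_{j+1},s_j},
\]
and Lemma \ref{short} gives $\|\vartheta_{s_{j+1},s_j}\|_{n;n}\le C2^{j/2}\sqrt{nT_n}$. We use part 1 of Theorem \ref{unif} with $l=n$ when $j<0$, and part 2 when $j\ge0$. This yields
\[
\|\theta\|_{\infty;n}\le C\sqrt{nT_n}\,\Big(\sum_{j<0}2^{j/2}2^{-j/4}+\sum_{j\ge0}2^{j/2}e^{-c2^j}\Big).\qedhere
\]
\end{proof}

\subsection{The probability of escaping mixing}

In the next definition the coordinate $x^2$ is taken in $[-\frac12,\frac12]$. The second case is needed only when the scalar is fed by a mean gradient alone.

\begin{definition}
A pair $(\phi,b)$ is \emph{admissible} if $\phi$ is smooth, $\|\phi\|_2=1$, and one of the following holds:
\begin{enumerate}
\item $b=0$;
\item $\phi$ depends only on $x^2$ and vanishes for $|x^2|\ge\frac18$, and $b=b_1(x^2)e_1$ vanishes for $|x^2|\le\frac14$.
\end{enumerate}
\end{definition}

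In this subsection $(\phi,b)$ is admissible. The constants may depend on $\phi$, but \emph{not on $b$}. We begin with a comparison of two solutions.

\begin{lemma}\label{compare}
For $0<t\le1$ we have $E\|S^{b}_t\phi-S_t\phi\|_2^2\le Ce^{-c/t}$. The same bound holds for the adjoints.
\end{lemma}

\begin{proof}
Only the second case needs a proof. Put $w_t=S^b_t\phi-S_t\phi$. Since $b\cdot\nabla$ annihilates functions of $x^2$, we have $ES^b_t(\phi^2)=ES_t(\phi^2)=e^{t\bar\kappa\Delta}(\phi^2)$. By \eqref{sub},
\[
Ew_t^2\le4e^{t\bar\kappa\Delta}(\phi^2)\le Ce^{-c/t}\qquad\text{on }\{|x^2|\ge3/16\}.
\]
Let $\eta\ge0$ be smooth, equal to $1$ on $\{|x^2|\le3/16\}$ and supported in $\{|x^2|<1/4\}$. On the latter set, $w$ solves the equation without drift or source. So \eqref{itof} gives
\[
E(w_t^2,\eta)\le\bar\kappa\int_0^tE(w_s^2,\Delta\eta)\,ds\le Ce^{-c/t}.
\]
This proves the first assertion. The second follows from part 3 of Proposition \ref{flow}, because $(\phi,-b)$ is admissible.
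\end{proof}

We measure the motion of $\phi$ by
\[
D(s,t)=1-(S^b_{s,t}\phi,\phi),\qquad\overline D(r,t)=D(r,t)+\frac1{t-r}\int_r^t\big(D(r,s)+D(s,t)\big)\,ds .
\]
The function $D$ is non-negative and continuous in $L^1(\Omega)$, and the integral is taken in that space. As $S^b_{s,t}$ is a contraction,
\begin{equation}\label{defect}
\|S^b_{s,t}\phi-\phi\|_2^2\le2D(s,t),\qquad\|(S^b_{s,t})^*\phi-\phi\|_2^2\le2D(s,t).
\end{equation}
For $r\le s\le t$ it follows that
\[
D(r,t)=D(r,s)+D(s,t)-\big(S^b_{r,s}\phi-\phi,(S^b_{s,t})^*\phi-\phi\big)\le2D(r,s)+2D(s,t).
\]
We also have $ES^b_{s,t}\phi=e^{(t-s)\bar\kappa\Delta}\phi$. Hence, for every $\tau>0$,
\begin{equation}\label{Dbar}
E\overline D(0,\tau)\le C\tau,\qquad\overline D(0,2\tau)\le C\big(\overline D(0,\tau)+\overline D(\tau,2\tau)\big).
\end{equation}
To a length $\ell$ we associate the time
\begin{equation}\label{tau}
\tau=\frac{\ell^2}{\kappa+\ell^\xi}\le\ell^\gamma .
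\end{equation}

\begin{proposition}\label{quiet}
There are $C_1,\ell_0>0$, with $C_1\ell_0^2\le1/2$, such that the following holds for $0<\ell\le\ell_0$. The event
\[
\cA=\big\{D(0,2\tau)\le C_1\ell^2,\ \ \overline D(0,2\tau)\le C_1\tau\big\}
\]
has probability at least $e^{-C_1\ell^{-d}}$. The operator $\overline S=E[S^b_{0,2\tau}\,|\,\cA]$ satisfies, for all integers $k\ge0$,
\begin{equation}\label{powers}
\|(\overline S^{\,*})^k\phi-\phi\|_2^2\le2C_1k\ell^2,\qquad(\overline S^{\,2k}\phi,\phi)\ge(1-C_1\ell^2)^{2k}.
\end{equation}
\end{proposition}

\begin{proof}
The random functions $\psi'=S_{0,\tau}\phi$ and $\psi''=S_{\tau,2\tau}^*\phi$ are independent and have the same law. Let $U_1,\dots,U_N$ be the sets of Lemma \ref{cover}, and $U$ their union. Consider the independent events
\begin{align*}
G'&=\{\psi'\in U,\ \ \|S^b_{0,\tau}\phi-\psi'\|_2\le\ell^2,\ \ \overline D(0,\tau)\le C\tau\},\\
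G''&=\{\psi''\in U,\ \ \|(S^b_{\tau,2\tau})^*\phi-\psi''\|_2\le\ell^2,\ \ \overline D(\tau,2\tau)\le C\tau\}.
\end{align*}
For $C$ large and $\ell$ small, each has probability at least $3/4$, by Lemmas \ref{cover} and \ref{compare} and by \eqref{Dbar}, \eqref{tau}.

Put $p_i'=P(G',\psi'\in U_i)$ and $p_i''=P(G'',\psi''\in U_i)$. Both are at most $p_i=P(\psi'\in U_i)$. Therefore
\[
\sum_i\min(p_i',p_i'')\ge\sum_i(p_i'+p_i''-p_i)\ge\frac12,
\]
and the Cauchy--Schwarz inequality gives $\sum_ip_i'p_i''\ge1/(4N)$. So, with probability at least $1/(4N)$, both $G'$ and $G''$ occur and $\psi',\psi''$ lie in the same set $U_i$. In that case
\[
(S^b_{0,2\tau}\phi,\phi)=\big(S^b_{0,\tau}\phi,(S^b_{\tau,2\tau})^*\phi\big)\ge(\psi',\psi'')-2\ell^2\ge1-C\ell^2,
\]
and $\overline D(0,2\tau)\le C\tau$ by \eqref{Dbar}. Since $N\le e^{C\ell^{-d}}$, this proves the bound on $P(\cA)$.

We next show that $\overline S$ is symmetric on a subspace containing $\phi$. Let $\cR$ be the identity in the first admissible case, and the reflection $x^1\mapsto-x^1$ in the second. It fixes $\phi$ and changes $b$ into $-b$. By Proposition \ref{flow} and the independence of increments, the families
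\[
(S^b_{s,t})\qquad\text{and}\qquad\big(\cR\,(S^b_{2\tau-t,2\tau-s})^*\,\cR\big),\qquad0\le s\le t\le2\tau,
\]
have the same law. They define the same event $\cA$. Hence $\overline S^{\,*}=\cR\overline S\cR$.

In the first case, $\overline S$ is thus symmetric. In the second, the translations in the directions $e_j$, $j\neq2$, preserve $\phi$, $b$ and the law of $W$, so they commute with $\overline S$. Then $\overline S$ and $\overline S^{\,*}$ preserve the space of functions of $x^2$, and they coincide on it.

In both cases $\phi$ has a spectral measure $\mu$, which is a probability on $[-1,1]$ with $\int(1-x)\,d\mu\le C_1\ell^2$. The first inequality in \eqref{powers} follows from $(1-x^k)^2\le2k(1-x)$, and the second from Jensen's inequality.
\end{proof}

Put $t_k=2k\tau$. Let $\cA_m$ be the event that the time shift of $\cA$ occurs on each of the intervals $[t_{k-1},t_k]$, $1\le k\le m$. The increments of $W$ on these intervals remain independent given $\cA_m$. Therefore
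\begin{equation}\label{Am}
P(\cA_m)\ge e^{-C_1m\ell^{-d}},\qquad E[S^b_{t_k,t_m}\,|\,\cA_m]=\overline S^{\,m-k}.
\end{equation}

\begin{theorem}\label{decay}
Let $\phi$ be smooth, with zero mean and $\|\phi\|_2=1$.
\begin{enumerate}
\item For $p\ge2$ and $t\ge T_p$,
\[
c\,e^{-Ct/T_p}\le\|S_t\phi\|_{2;p}\le\|S_t\phi\|_{\infty;p}\le Ce^{-ct/T_p}.
\]
\item For $C\le t\le c/\kappa$,
\[
\exp\big(-Ct^{(d+2)/\xi}\big)\le P\big(\|S_t\phi\|_2\ge\tfrac12\big)\le\exp\big(-ct^{(d+2)/\xi}\big).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The upper bound in 1 is Theorem \ref{unif}. For the lower bound, take $b=0$ and $\ell=\ell_0p^{-1/(d+2)}$, so that $\tau\asymp\ell^2T_p$ and $\ell^{-d}/p\asymp\ell^2$. Let $m$ be the smallest even integer with $t_m\ge t$. The $L^2$-norm decreases in time, so \eqref{Am} and \eqref{powers} give
\[
\|S_t\phi\|_{2;p}\ge P(\cA_m)^{1/p}\,(\overline S^{\,m}\phi,\phi)\ge e^{-Cm\ell^2}\ge c\,e^{-Ct/T_p}.
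\]

For the upper bound in 2, take $p=(t/L)^{(d+2)/\xi}$, so that $t/T_p\ge L$. If $L$ is a large constant, part 1 gives $\|S_t\phi\|_{2;p}\le1/(2e)$. Markov's inequality then bounds the probability by $e^{-p}$.

For the lower bound in 2, put $\delta=1/(32C_1)$, $\ell^\xi=\delta/(2t)$ and $m=\lfloor\delta\ell^{-2}\rfloor$. In the stated range of $t$ we have $\ell\le\ell_0$, $m\ge1$ and $\kappa\le\ell^\xi$, whence $t_m\ge t$. By \eqref{powers}, $E[(S_{t_m}\phi,\phi)\,|\,\cA_m]\ge3/4$. Since $(S_{t_m}\phi,\phi)\le1$, we get
\[
P\big(\|S_t\phi\|_2\ge\tfrac12\big)\ge\tfrac12P(\cA_m)\ge\tfrac12e^{-C\ell^{-d-2}}.\qedhere
\]
\end{proof}

\subsection{Maximum principle and tails}

\begin{theorem}\label{moments}
For all $p\ge2$ and $\kappa\in]0,1]$,
\[
c\sqrt{pT_p}\le\big(E|\Theta|^p\big)^{1/p}\le\big(E\|\theta\|_\infty^p\big)^{1/p}\le C\sqrt{pT_p}.
\]
\end{theorem}

\begin{proof}
The upper bound is Proposition \ref{upper}. For $T>0$ we have $\theta_T=S_T\theta_0+\vartheta_{0,T}$. Here $\theta_0$ has zero expectation and is independent of the increments of the noises on $[0,T]$. By Jensen's inequality,
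\[
(E|\Theta|^p)^{1/p}=\|\theta_T\|_{p;p}\ge\|\vartheta_{0,T}\|_{2;p}.
\]
It is therefore enough to find, for each $p\ge1$, a time $T\asymp T_p$ such that
\begin{equation}\label{goal}
\|\vartheta_{0,T}\|_{2;2p}\ge c\sqrt{pT}.
\end{equation}

\emph{Step 1: a change of measure.} Let $A>0$. We define a probability $P^A$, an admissible pair $(\phi,b)$ and a smooth function $q$ with $(q,\phi)\ne0$. Only $P^A$ and $b$ will depend on $A$.

If some $f_j$ is not zero, let $P^A$ give the drift $A$ to $\widetilde B^j$ on $[0,T]$. We take $q=f_j$, $\phi=f_j/\|f_j\|_2$ and $b=0$.

Otherwise $g\ne0$, and we may assume that $g\cdot e_1\neq0$. Let $\chi(x^2)$ be smooth, with zero mean, and equal to $1$ for $|x^2|\le1/4$. Let $P^A$ give the drift $A\chi e_1$ to $W$ on $[0,T]$. This adds the term $-A\chi\,e_1\cdot(\nabla u+g)\,dt$ to \eqref{ito}. We pass to the moving frame, replacing $u_t$ by $u_t(\cdot+Ate_1)$, which preserves the $L^2$-norm. By L\'evy's theorem, the translated noise again satisfies (H). The new equation has the drift $b=A(\chi-1)e_1$ and the additional source $Aq\,dt$, where $q=-(g\cdot e_1)\chi$. We fix any $\phi\ge0$ as in the second admissible case.

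In both cases Girsanov's theorem gives $E(dP^A/dP)^2\le e^{CA^2T}$. By linearity, the law of $\|\vartheta_{0,T}\|_2$ under $P^A$ is the law under $P$ of
\begin{equation}\label{tilt}
\|Av+\vartheta^b_{0,T}\|_2,\qquad\text{where }v=\int_0^TS^b_{s,T}\,q\,ds .
\end{equation}

\emph{Step 2: a lower bound for $v$.} Choose $\delta>0$ with $4\sqrt{2C_1\delta}\,\|q\|_2\le|(q,\phi)|$. Then choose $\ell_1\le\min(\ell_0,1)$ with $\ell_1^\gamma\le\delta$. We set
\[
\ell=\ell_1p^{-1/(d+2)},\qquad m=\lfloor\delta\ell^{-2}\rfloor,\qquad T=t_m .
\]
These choices do not depend on $A$. We have $m\ge1$, $\tau\le\delta$, $T\asymp T_p$ and $P(\cA_m)\ge e^{-Cp}$. By \eqref{Am},
\[
E[(v,\phi)\,|\,\cA_m]=\sum_{k=1}^m\int_{t_{k-1}}^{t_k}E\big[\big(S^b_{s,t_k}q,\ (\overline S^{\,*})^{m-k}\phi\big)\,\big|\,\cA_m\big]\,ds .
\]
By \eqref{powers} and \eqref{defect}, the scalar product inside differs from $(q,\phi)$ by at most
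\[
\|q\|_2\Big(\sqrt{2C_1\delta}+\sqrt{2D(s,t_k)}\Big).
\]
On $\cA_m$, the average of $D(s,t_k)$ over $[t_{k-1},t_k]$ is at most $C_1\tau\le C_1\delta$. Hence $|E[(v,\phi)\,|\,\cA_m]|\ge\frac12T|(q,\phi)|$, and
\[
\|v\|_{2;p}\ge\tfrac12P(\cA_m)^{1/p}\,T\,|(q,\phi)|\ge cT,
\]
with $c$ independent of $A$.

\emph{Step 3: conclusion.} By Lemma \ref{short}, $\|\vartheta^b_{0,T}\|_{2;p}\le C\sqrt{pT}$, again independently of $A$. Take $A=L\sqrt{p/T}$, where $L$ is a large constant. Then the $L^p(\Omega)$-norm of \eqref{tilt} is at least $\sqrt{pT}$. By the Cauchy--Schwarz inequality,
\[
(pT)^{p/2}\le E^A\|\vartheta_{0,T}\|_2^p\le e^{CL^2p}\,\big(E\|\vartheta_{0,T}\|_2^{2p}\big)^{1/2}.
\]
This is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $\Psi(p)=\sqrt{pT_p}$ is continuous and increasing, and $\Psi(2p)\le2\Psi(p)$. Let $c,C$ be the constants of Theorem \ref{moments}. For $p\ge2$, the Markov and Paley--Zygmund inequalities give
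\[
P\big(\|\theta\|_\infty>eC\Psi(p)\big)\le e^{-p},\qquad P\big(|\Theta|>\tfrac c2\Psi(p)\big)\ge(1-2^{-p})^2\Big(\frac c{2C}\Big)^{2p}.
\]
The equation $\Psi(p)=s$ reads $p=\kappa s^2+s^2p^{-\xi/(d+2)}$. For large $s$ its solution satisfies $p\asymp\kappa s^2+s^\beta$, because $\beta(1+\frac\xi{d+2})=2$.
\end{proof}

\begin{remark}
By Theorem \ref{moments}, the laws of $\Theta$ are tight as $\kappa\to0$ and all moments pass to the limit. Every limit law therefore satisfies the bounds of Theorem \ref{main} with $\kappa=0$. These bounds describe the far tail up to constants in the exponent. They do not exclude a bounded range of $s$ in which the law looks exponential.
\end{remark}

\section{Appendix}

The first two lemmas were used in Section 3.1, and the third in Section 4.2.

\begin{lemma}\label{poincare}
Let $z_1,\dots,z_{n-1}\in Q$, and let $\rho$ be the distance to $\partial Q\cup\{z_1,\dots,z_{n-1}\}$. If $u\in C^1(\overline Q)$ has zero mean, then
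\[
\int_Qu^2\le Cn\int_Q\rho^\xi|\nabla u|^2 .
\]
\end{lemma}

\begin{proof}
Let $B$ be the ball of radius $1/4$ at the centre of $Q$, and $u_B$ the average of $u$ on $B$. Let $V_x$ be the convex hull of $B\cup\{x\}$. Integrating $\nabla u$ along the segments from $x$ to $B$ gives
\[
|u(x)-u_B|\le C\int_{V_x}|x-y|^{1-d}\,|\nabla u(y)|\,dy .
\]
With $\eps=\gamma/2$, the Cauchy--Schwarz inequality yields
\[
|u(x)-u_B|^2\le C\int_Q\frac{\rho(y)^\xi|\nabla u(y)|^2}{|x-y|^{d-\eps}}\,dy\ \int_{V_x}\frac{\rho(y)^{-\xi}}{|x-y|^{d-2+\eps}}\,dy .
\]
For $y\in V_x$, convexity gives $\operatorname{dist}(y,\partial Q)\ge c|x-y|$. Hence
\[
\rho(y)^{-\xi}\le C|x-y|^{-\xi}+\sum_j|y-z_j|^{-\xi}.
\]
Since $\xi+d-2+\eps<d$, the integral over $V_x$ is at most $Cn$. We integrate in $x$ and use $\int u^2\le\int|u-u_B|^2$.
\end{proof}

\begin{lemma}\label{chain}
Consider the blocks $K$ of side $2\ell$ of Section 3.1, with centres $x_K$, and let $\eps>0$. There are linear operators $R_K$ on $L^2(Q)$ such that, for all $v\in L^2(Q)$ and all $u\in L^2(Q)$ with zero mean,
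\[
(u,v)=\sum_K(\pi_Ku,R_Kv),\qquad\|R_Kv\|_2^2\le C_\eps\,\ell^{d-2}\int_Q(\ell+|x-x_K|)^{2-d-\eps}\,v(x)^2\,dx .
\]
\end{lemma}

\begin{proof}
Let $\bar u$ be the function which equals, on each cell, the average of $u$ on that cell. We assign each cell, and each pair of cells with a common face, to a block which contains it.

For almost all $x,y\in Q$, the segment $[x,y]$ passes through distinct cells, and consecutive ones have a common face. Summing the differences of the averages along this chain, we obtain
\[
\bar u(x)-\bar u(y)=\sum_K(u,\omega_K^{x,y}).
\]
Here $\omega^{x,y}_K$ is a sum of a bounded number of functions $\ell^{-d}(1_L-1_{L'})$, where $L,L'$ are cells in $K$. So $\omega_K^{x,y}$ lies in the range of $\pi_K$ and has norm at most $C\ell^{-d/2}$. It vanishes unless $[x,y]$ meets $K$. We define
\[
R_Kv=\sum_{L\text{ assigned to }K}\pi_Lv+\iint_{Q\times Q}\omega_K^{x,y}\,v(x)\,dx\,dy .
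\]
Then $R_K=\pi_KR_K$. Since $\bar u$ has zero mean,
\[
\sum_K(u,R_Kv)=(u-\bar u,v)+(\bar u,v)=(u,v).
\]

The first term of $R_Kv$ has squared norm at most $\int_Kv^2$, which satisfies the required bound. For fixed $x$, the points $y$ such that $[x,y]$ meets $K$ form a set of measure at most $C\ell^{d-1}(\ell+|x-x_K|)^{1-d}$. So the second term has norm at most
\[
C\ell^{d/2-1}\int_Q(\ell+|x-x_K|)^{1-d}\,|v(x)|\,dx .
\]
We conclude by the Cauchy--Schwarz inequality, since $\int_Q|x-x_K|^{\eps-d}dx\le C_\eps$.
\end{proof}

\begin{lemma}\label{cover}
Let $\phi$ be smooth with $\|\phi\|_2=1$, let $0<\ell\le1/2$, and let $\tau$ be given by \eqref{tau}. There are disjoint Borel sets $U_1,\dots,U_N\subset L^2(\T)$, with $N\le e^{C\ell^{-d}}$, such that
\[
P\Big(S_\tau\phi\in\bigcup_iU_i\Big)\ge\frac78,\qquad(\psi',\psi'')\ge1-C\ell^2\quad\text{for all }\psi',\psi''\in U_i .
\]
\end{lemma}

\begin{proof}
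Put $V_t(z)=1-E(S_t\phi(\cdot+z),S_t\phi)$. This function is continuous. By \eqref{moment} with $n=2$, it is a weak solution of
\[
\partial_tV=\operatorname{div}(a\nabla V),\qquad a(z)=2\kappa I+\Gamma(0)-\Gamma(z).
\]
Let $w(z)=\ell^2+\sum_j\sin^2(\pi z^j)$. We have $V_0=\frac12\|\phi(\cdot+z)-\phi\|^2_2\le Cw$. Since $\operatorname{div}a=0$,
\[
\operatorname{div}(a\nabla w)=a:\nabla^2w\le C(\kappa+|z|^\xi)\le Cw/\tau .
\]
The maximum principle gives $V_t\le Ce^{Ct/\tau}w$. So $V_\tau(z)\le C\ell^2$ for $|z|\le\ell$.

Let $\psi=S_\tau\phi$, and recall that $\|\psi\|_2\le1$. We have shown that $E(1-\|\psi\|_2^2)\le C\ell^2$, and that $E\|\psi(\cdot+z)-\psi\|^2_2\le C\ell^2$ for $|z|\le\ell$. We average the second bound over $z$ and use Markov's inequality. With probability at least $7/8$,
\begin{equation}\label{set}
1-C\ell^2\le\|\psi\|_2^2\le1,\qquad\sum_k\min(|k|^2,\ell^{-2})\,|\hat\psi(k)|^2\le C .
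\end{equation}

If $\psi$ satisfies \eqref{set}, its part with frequencies $|k|>1/\ell$ has norm at most $C\ell$. The remaining part lies in an ellipsoid with semi-axes $C/(1+|k|)\ge\ell$, $|k|\le1/\ell$. By the usual comparison of volumes, this ellipsoid is covered by at most
\[
\prod_{|k|\le1/\ell}\frac{3C}{\ell(1+|k|)}\le e^{C'\ell^{-d}}
\]
balls of radius $\ell$. The set \eqref{set} can thus be partitioned into that many Borel sets of diameter at most $C\ell$. For two elements of one of these sets,
\[
(\psi',\psi'')=\tfrac12\big(\|\psi'\|_2^2+\|\psi''\|_2^2-\|\psi'-\psi''\|_2^2\big)\ge1-C\ell^2 .\qedhere
\]
\end{proof}

\end{document}
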